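\documentclass[a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Db}{\mathrm{D}^{b}}
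\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tP}{\widetilde{\mathbb{P}}}

\begin{document}

\title[A semiorthogonal McKay correspondence]{A semiorthogonal McKay correspondence\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a finite group $G$ acting on a smooth quasiprojective variety $M$ over $\C$ and a projective crepant resolution $Y$ of $M/G$, we realize $\Db(Y)$ as a semiorthogonal component of $\Db_G(\tM)$, where $\tM$ is the wonderful blow-up of $M$ along the fixed loci, and we determine the other components. There is no restriction on the group or on the dimension, and it suffices that $K_Y$ be nef over $M/G$. It follows that every such resolution is a fine moduli space of complexes of equivariant sheaves on $\tM$.
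\end{abstract}

\maketitle

\section*{Introduction}

Let a finite group $G$ act on a smooth quasiprojective variety $M$ of dimension $n$, with stabilizers of determinant one, and let $Y$ be a projective crepant resolution of $X=M/G$. The McKay correspondence predicts that the geometry of $Y$ can be read off from the equivariant geometry of $M$. This prediction has two precise forms.

The first one is that $Y$ should be a moduli space of equivariant sheaves. For $G\subset Sl_3(\C)$ and $M=\C^3$, every $Y$ is a moduli space of $\theta$--stable $G$--constellations. This is due to Craw and Ishii \cite{CI} for abelian groups and to Yamagishi \cite{Yam} in general. Becker and Terpereau \cite{BT} extended the construction of these moduli spaces to infinite reductive groups, and asked whether it produces all crepant resolutions.

The second form is Reid's conjecture \cite{Rei} that $\Db(Y)$ is equivalent to the equivariant derived category $\Db_G(M)$. Bridgeland, King and Reid \cite{BKR} prove it for the $G$--Hilbert scheme under a bound on the dimension of the fibre product, which always holds if $n\leq 3$. Bezrukavnikov and Kaledin \cite{BK} treat symplectic linear groups and Kawamata \cite{Kaw1} abelian ones. Variants for subgroups of $Gl_2(\C)$ and $Gl_3(\C)$ are found in \cite{IU,Kaw2}. For arbitrary $G$ and $Y$ in dimension $n\geq 4$, motivic integration determines the Hodge numbers of $Y$ \cite{Bat,DL}. The only categorical comparison known to us in this generality is to embed both categories into that of a common resolution of $Y$ and $[M/G]$. Such a resolution depends on $Y$ and is obtained by blowing up unknown centres, so it gives no control over $\Db(Y)$.

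In this article, we show that a single explicit space works for all $Y$. Let $\tM$ be the wonderful blow-up of $M$, which is obtained by blowing up the fixed loci of the subgroups of $G$ in order of increasing dimension. In general there is no morphism from $\tM$ to $Y$, and $\tM/G$ need not contain any of the exceptional divisors of $Y$:
$$\xymatrix{
 & [\tM/G] \ar[ld] \ar@{-->}[rd] & \\
[M/G] \ar[dr] & & Y \ar[dl]\\
 & X &
}$$
If $S_c$ denotes the centre of codimension $c$, Orlov's formula \cite{Orl,BS} for the left hand arrow reads
\begin{equation}\label{orlov}
\Db_G(\tM)=\langle \cB_2,\ldots,\cB_n,\ \Db_G(M)\rangle,
\end{equation}
where $\cB_c$ consists of $c-1$ copies of $\Db_G(S_c)$. Our main result, Theorem \ref{main}, is a decomposition of the same shape for the dashed arrow:
\begin{equation}\label{ours}
\Db_G(\tM)=\langle \cA_2,\ldots,\cA_n,\ \Db(Y)\rangle.
\end{equation}
Here $\cA_c$ consists of $c-1$ copies of the derived category of each component of a smooth Deligne--Mumford stack over $S_c/G$. The fibres of this stack come from the fixed locus of the dilations on a transversal slice of $Y$. Thus these fixed loci play the role which the representations of the stabilizers play in \eqref{orlov}. The theorem also covers arbitrary stabilizers and all resolutions with relatively nef canonical class.

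We draw two consequences. Every $Y$ is a fine moduli space of complexes of equivariant sheaves on $\tM$, whose general member is the structure sheaf of a free orbit (Theorem \ref{moduli}). This is a derived form of the theorem of Craw and Ishii, valid for all finite groups in all dimensions. Further, if $M$ is a representation, then the derived category of each fixed component of the dilations on $Y$ embeds into a category with a full exceptional collection (Theorem \ref{exceptional}).

We do not prove Reid's conjecture itself, since we cannot cancel the $\cA_c$ against the $\cB_c$. Likewise, our moduli description uses complexes on $\tM$ rather than $\theta$--stable sheaves on $M$.

The idea of the proof is to let $Y$ follow the deformation of $M$ to the normal cone of the deepest stratum. The total space stays smooth and carries an action of $\Gm$. We know very little about its fixed components, but crepancy determines the sum of the weights along each of them. This forces all wall crossings to go in the same direction. After the last wall the deepest stratum has disappeared, and we can repeat the process. In the end $G$ has been replaced by the infinite reductive group $G\times\Gm^n$.

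Several ingredients are taken from the literature. The description of a birational map by a $\Gm$--action goes back to Thaddeus \cite{Tha} and W{\l}odarczyk \cite{Wlo}. The effect of one wall crossing on derived categories is due to Ballard, Favero and Katzarkov \cite{BFK} and to Halpern-Leistner \cite{HL}; see \cite{BD} for its application to root stacks. Local product decompositions and dilations of crepant resolutions were used by Kaledin \cite{Kal1,Kal2} in the symplectic case. The variety $\tM$ is a wonderful model in the sense of \cite{DP,Li}, and it is built in the manner of Kirwan's partial desingularization \cite{Kir}. The closest earlier results are those of Abuaf \cite{Abu} and of Krug, Ploog and Sosna \cite{KPS}. They consider cyclic groups acting by scalars on the normal bundle of the fixed locus, so that $\tM/G$ is itself the resolution.

The plan is the following. In Section \ref{secblowup} we write $\tM$ as a torus quotient of an iterated deformation to the normal cone. In Section \ref{secres} we prove that $Y$ is locally a product along the strata, and we use this to extend $Y$ over the deformation space. Section \ref{secwalls} deals with the wall crossings. In Section \ref{secmain} we combine these results to obtain the decomposition and its consequences. The outlook (Section \ref{secoutlook}) collects the questions which remain open.

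\section{The wonderful blow-up}\label{secblowup}

We first fix notation and describe the stratification by the codimension of the fixed loci. Then we recall the deformation to the normal cone, which removes one stratum at the price of one additional factor $\Gm$. By iterating it we obtain the wonderful blow-up.

\subsection{Definitions}

All varieties are defined over $\C$. Throughout, $G$ is a finite group and $T$ is a torus, possibly trivial. For an algebraic group $K$ acting on a variety $N$, we write $\Db_K(N)$ for the bounded derived category of $K$--equivariant coherent sheaves.

\begin{definition}
A \textit{$(G,T)$--variety} is a smooth connected quasiprojective variety $N$ with an action of $G\times T$ such that $G$ acts faithfully. It is \textit{unimodular} if every stabilizer $G_x$ acts on $T_xN$ with determinant one. We denote by $c(x)$ the codimension of $(T_xN)^{G_x}$ in $T_xN$ and set
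$$N^{(c)}:=\{x\in N\mid c(x)=c\}.$$
The \textit{depth} of $N$ is the maximum of the $c(x)$.
\end{definition}

Every $G_x$ acts faithfully on $T_xN$, so $N^{(0)}$ is the locus where $G$ acts freely.

Let $X=N/G$, let $x\in N$ and $H=G_x$. We write $T_xN=A\oplus W$, where $A=(T_xN)^H$ and $W$ is the $H$--stable complement. By Luna's slice theorem \cite{Lun} there are an $H$--stable affine open neighbourhood $U$ of $x$ and an $H$--equivariant \'etale morphism $\psi\colon U\to A\oplus W$ with $\psi(x)=0$ such that both maps
\begin{equation}\label{chart}
X\ \longleftarrow\ X':=U/H\ \longrightarrow\ X'':=A\times W/H
\end{equation}
are \'etale and
\begin{equation}\label{cartesian}
G\times^HU\cong N\times_XX',\qquad U\cong (A\oplus W)\times_{X''}X'.
\end{equation}
We call this a \textit{chart} at $x$. We may replace $X'$ by any affine open neighbourhood of the image of $x$.

\begin{lem}\label{strata}
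Each $N^{(c)}$ is $G\times T$--stable, locally closed and smooth of pure codimension $c$, with tangent space $(T_xN)^{G_x}$ at $x$. If $N$ has depth at most $c$, then $N^{(c)}$ is closed.
\end{lem}

\begin{proof}
Take a chart at $x$ and a point $y\in U$ with $\psi(y)=(a,w)$. By \eqref{cartesian} we have $G_y=H_w$, so $c(y)$ is the codimension of $W^{H_w}$ in $W$. Since $w\in W^{H_w}$, we get $c(y)\leq \dim W=c(x)$, with equality if and only if $w=0$. Thus the function $c$ is upper semicontinuous and $U\cap N^{(c(x))}=\psi^{-1}(A)$. Stability under $G\times T$ is clear.
\end{proof}

\begin{definition}\label{defwonderful}
Let $M$ be a $(G,T)$--variety of dimension $n$ and put $M_n:=M$. For $c=n,\ldots,1$, let $S_c$ be the closure of $M^{(c)}$ in $M_c$ and let $M_{c-1}:=\Bl_{S_c}M_c$. We call $\tM:=M_0$ the \textit{wonderful blow-up} of $M$.
\end{definition}

This makes sense because $M_c\to M$ is an isomorphism over the open subset $M^{\leq c}:=\{x\mid c(x)\leq c\}$. We will see that all $S_c$ and $M_c$ are smooth.

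\subsection{Deformation to the normal cone}\label{deformation}

Let $c\geq1$, let $N$ be a $(G,T)$--variety of depth at most $c$, and let $\cI$ be the ideal sheaf of $S:=N^{(c)}$. We consider
$$B:=\Spec_N\bigoplus_{k\in\Z}\cI^k\,t^{-k},\qquad\text{where }\cI^k=\cO_N\text{ for }k\leq0.$$
This is the deformation to the normal cone of $S$ \cite[Chapter 5]{Ful}. It is smooth and connected, and so is the morphism $t\colon B\to\A^1$ smooth. The open subset $\{t\neq0\}$ is $N\times\Gm$, and $B^0:=\{t=0\}$ is the normal bundle of $S$. If $S$ is empty, then $B=N\times\Gm$.

The group $G\times T$ acts on $B$ and fixes $t$. We let $s\in\Gm$ act in such a way that $\varphi(s\cdot b)=s^k\varphi(b)$ for $\varphi\in\cI^kt^{-k}$. Let $B^\infty\cong S\times\A^1$ be the zero locus of $\cI t^{-1}$. Then $\lim_{s\to0}s\cdot b$ exists exactly for $b\in B^0$, and $\lim_{s\to\infty}s\cdot b$ exists exactly for $b\in B^\infty$. We put
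$$N^+:=B\setminus B^\infty.$$
For a local section $g$ of $\cI$, the localization of the above algebra at $gt^{-1}$ has degree zero part $\cO_N[\cI/g]$. Hence $N^+$ is a principal $\Gm$--bundle over $\Bl_SN$.

In the linear case $N=A\oplus W$, $S=A$, we have $B=A\times W\times\A^1$. The map to $N$ and the action are given by
\begin{equation}\label{linearB}
(a,w,t)\longmapsto(a,tw),\qquad s\cdot(a,w,t)=(a,sw,s^{-1}t),
\end{equation}
and $B^\infty=\{w=0\}$. The formation of $B$ commutes with \'etale base change. So for a chart at $x\in S$ and $B_U:=B\times_NU$, we deduce from \eqref{cartesian} that
\begin{equation}\label{chartB}
G\times^HB_U\cong B\times_XX',\qquad B_U\cong(A\times W\times\A^1)\times_{X''}X'.
\end{equation}

\begin{lem}\label{depth}
$N^+$ is a $(G,T\times\Gm)$--variety of depth at most $c-1$. It is unimodular if $N$ is.
\end{lem}

\begin{proof}
Over $N\setminus S$ the variety $N^+$ is the product with $\Gm$. Consider a point of $N^+$ over $x\in S$. By \eqref{chartB} it has the same stabilizer and the same tangent representation as a point $(a,w,t)$ with $w\neq0$. This stabilizer is $H_w\subset H$, and its fixed space in $W$ contains $w$. As $\dim W=c$, both assertions follow.
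\end{proof}

\subsection{The wonderful blow-up as a torus quotient}

Let $M$ be a $(G,T)$--variety of dimension $n$ and let $T_c:=T\times\Gm^{n-c}$. By Lemma \ref{depth} we can define $(G,T_c)$--varieties $N_c$ of depth at most $c$ by
\begin{equation}\label{tower}
N_n:=M,\qquad N_{c-1}:=N_c^+\quad\text{for }c=n,\ldots,1.
\end{equation}
In particular $G$ acts freely on $N_0$.

\begin{prop}\label{torsor}
The variety $N_c$ is a $G\times T$--equivariant principal $\Gm^{n-c}$--bundle over $M_c$. For $c\geq1$, the stratum $N_c^{(c)}$ is the preimage of $S_c$. In particular,
$$\Db_{T_0}(N_0/G)\cong\Db_{G\times T_0}(N_0)\cong\Db_{G\times T}(\tM).$$
\end{prop}

\begin{proof}
The functions $t$ of the successive steps define a $G$--invariant morphism $\tau_c\colon N_c\to\A^{n-c}$. By construction,
$$\tau_c^{-1}(\Gm^{n-c})=M^{\leq c}\times\Gm^{n-c}.$$
We show by descending induction that $N_c$ is a principal bundle over $M_c$ and that $\tau_c$ is smooth. This is trivial for $c=n$.

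Assume it for some $c\geq1$ and let $S=N_c^{(c)}$. At $x\in S$ the differential of $\tau_c$ is surjective and $G_x$--invariant, so it is surjective on $(T_xN_c)^{G_x}=T_xS$. Hence $\tau_c|_S$ is smooth, and $M^{(c)}\times\Gm^{n-c}$ is dense in $S$. It follows that $S$ is the preimage of $S_c$. Therefore $S_c$ is smooth and $\Bl_SN_c=N_c\times_{M_c}M_{c-1}$. Since $N_{c-1}$ is an equivariant principal $\Gm$--bundle over $\Bl_SN_c$, it is a principal $\Gm^{n-c+1}$--bundle over $M_{c-1}$.

It remains to see that $(\tau_c,t)$ is smooth on $B$. This is clear where $t\neq0$. Along $B^0$ it holds because $t$ is smooth and $\tau_c|_{B^0}$ is the composite of the smooth morphisms $B^0\to S\to\A^{n-c}$.
\end{proof}

\section{Minimal resolutions along the strata}\label{secres}

In the last section we only modified $N$. Now we show that a resolution of $N/G$ can be carried along. In Subsection \ref{ideal} we write the resolution as the blow-up of an ideal defined by valuations. In Subsection \ref{product} we prove that this ideal is constant along the strata and homogeneous in the normal directions. This allows us to resolve $B/G$ in Subsection \ref{extend}.

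\subsection{The ideal of a minimal resolution}\label{ideal}

Let $N$ be a $(G,T)$--variety. The quotient $X=N/G$ is $\Q$--factorial and klt \cite[\S5.1, \S5.2]{KM}.

\begin{definition}
A \textit{minimal resolution} of $X$ is a projective birational morphism $f\colon Y\to X$ such that $Y$ is smooth and $K_Y$ is $f$--nef.
\end{definition}

By the negativity lemma \cite[Lemma 3.39]{KM}, all exceptional prime divisors $E_j$ of a minimal resolution have discrepancy at most $0$. If $N$ is unimodular, then $X$ is Gorenstein and hence canonical. In this case the minimal resolutions are exactly the projective crepant resolutions.

Since $X$ is $\Q$--factorial, there is an effective divisor $E=\sum e_jE_j$ such that $-E$ is $f$--ample \cite[Lemma 2.62]{KM}. After passing to a multiple of $E$ we have
\begin{equation}\label{defa}
Y=\Bl_{\fa}X,\qquad\text{where}\quad\fa:=f_*\cO_Y(-E)\subset\cO_X.
\end{equation}
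If $X$ is smooth, there are no $E_j$, and $f$ is an isomorphism.

Over a klt variety there are only finitely many exceptional divisors of discrepancy at most $0$ \cite[Proposition 2.36]{KM}. A divisible group acts trivially on any finite set. So a divisible group of automorphisms fixes the valuation of each of these divisors. In particular $\fa$ is $T$--stable, and the action of $T$ lifts uniquely to $Y$.

\subsection{The local product structure}\label{product}

We fix a minimal resolution $f\colon Y\to X$, a point $x\in N$ and a chart \eqref{chart} at $x$. The group $\Gm$ acts on $W/H$ by dilations.

\begin{prop}\label{localproduct}
After shrinking the chart, there is a homogeneous ideal $\fa_x\subset\C[W]^H$ with $\fa\cdot\cO_{X'}=\fa_x\cdot\cO_{X'}$. The blow-up $Y_x^\perp:=\Bl_{\fa_x}(W/H)$ is a $\Gm$--equivariant minimal resolution of $W/H$, and
$$Y\times_XX'\cong Y_x^\perp\times_{W/H}X'.$$
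\end{prop}

We call $Y_x^\perp$ the \textit{transversal slice} of $Y$ at $x$.

\begin{proof}
The divisible group $\Gamma:=A\times\Gm$ acts on $X''=A\times W/H$ by translations of $A$ and dilations of $W$. Its Lie algebra is spanned by the derivations $\partial/\partial z_i$, where the $z_i$ are linear coordinates on $A$, and by the Euler derivation $\varepsilon$ of $\C[W]^H$. Let $\xi$ be one of them. It lifts uniquely to $X'$. We claim that it preserves $\fa\cdot\cO_{X'}$.

First let $v$ be the valuation of an exceptional divisor over $X''$ of discrepancy at most $0$. It is fixed by $\Gamma$. So the ideals $\{\varphi\mid v(\varphi)\geq k\}$ are $\Gamma$--submodules of $\cO(X'')$, and they are stable under $\xi$. This means that
\begin{equation}\label{valuation}
v(\xi\varphi)\geq v(\varphi)
\end{equation}
for regular functions $\varphi$. By the Leibniz rule the same holds for rational functions.

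By flat base change, $\fa\cdot\cO_{X'}$ is defined by lower bounds on the valuations $v'$ of the components of $E\times_XX'$. Each $v'$ belongs to an exceptional divisor over $X'$ of discrepancy at most $0$. Let $v$ be its restriction to $\C(X'')$, which is again divisorial. The localization of the \'etale $\cO_v$--algebra $\cO_v\otimes_{\cO(X'')}\cO(X')$ at the centre of $v'$ is a discrete valuation ring of $\C(X')$ dominated by $\cO_{v'}$. Hence it equals $\cO_{v'}$. In particular $v$ is exceptional over $X''$ and has the same discrepancy as $v'$, so it satisfies \eqref{valuation}. Therefore $\xi$ is a derivation of $\cO_v$ preserving the maximal ideal. By \'etaleness the same is true for $\cO_{v'}$. Thus $v'$ satisfies \eqref{valuation}, and the claim follows.

The completed local ring of $X'$ at the image of $x$ is $R[[z]]$, where $R$ is the completion of $\C[W]^H$ at the origin. The ideal $\widehat\fa=\fa\cdot R[[z]]$ is closed, and it is stable under $\varepsilon$ and all $\partial/\partial z_i$. Let $\varphi=\sum_\alpha\varphi_\alpha z^\alpha\in\widehat\fa$ with $\varphi_\alpha\in R$. Then Taylor's formula gives
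$$\varphi_0=\sum_\alpha\frac{(-z)^\alpha}{\alpha!}\,\partial^\alpha\varphi\ \in\ \widehat\fa.$$
Applying this to the derivatives of $\varphi$, we see that all $\varphi_\alpha$ lie in $\widehat\fa$. So $\widehat\fa$ is generated by $\widehat\fa\cap R$. The latter ideal is closed and stable under $\varepsilon$, so it contains the homogeneous components of its elements. Let $\fa_x\subset\C[W]^H$ be the ideal generated by these components. Then $\fa\cdot\cO_{X'}$ and $\fa_x\cdot\cO_{X'}$ have the same completion, and they agree after shrinking $X'$.

The isomorphism in the statement follows because blowing up commutes with flat base change. The morphism $X'\to W/H$ is smooth, so $Y_x^\perp$ is a minimal resolution over its image. This image is an open neighbourhood of the origin and thus meets every $\Gm$--orbit. Since $\fa_x$ is homogeneous, $Y_x^\perp$ is a minimal resolution over all of $W/H$.
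\end{proof}

If $\Gm$ acts on a smooth variety, we denote by $\mu(y)$ the sum of the weights on the tangent space at a fixed point $y$. This number is constant along each connected component $F$ of the fixed locus, and we also write $\mu(F)$ for it.

\begin{lem}\label{weights}
Let $H\subset Gl(W)$ be any finite subgroup and let $y$ be a fixed point of the dilations on a minimal resolution of $W/H$. Then $\mu(y)\geq\dim W$. Equality holds if $H\subset Sl(W)$.
\end{lem}

\begin{proof}
Let $\omega$ be the canonical bundle of the resolution and $dw$ a constant volume form on $W$. By the base point free theorem \cite[Theorem 3.24]{KM}, some power $\omega^m$ with $m\geq1$ is globally generated. So it has a section $\sigma$ which is an eigenvector of $\Gm$ and does not vanish at $y$. Evaluating at $y$ we find $s^*\sigma=s^{m\mu(y)}\sigma$.

The resolution is an isomorphism over the smooth locus of $W/H$. Hence the pullback of $\sigma$ to $W$ is regular outside a subset of codimension at least two. It is therefore of the form $\varphi\cdot(dw)^m$ with a homogeneous polynomial $\varphi$, and
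$$m\,\mu(y)=\deg\varphi+m\dim W.$$
If $H\subset Sl(W)$, the resolution is crepant and we can take $m=1$ and $\sigma=dw$.
\end{proof}

\subsection{Resolving the deformation space}\label{extend}

Assume now that $N$ has depth at most $c$ with $c\geq1$, and let $S$ and $B$ be as in Subsection \ref{deformation}. The open subset $\{t\neq0\}$ of $B/G$ is $X\times\Gm$. Let $\fb\subset\cO_{B/G}$ be the ideal of those functions whose restriction to this subset lies in $\fa\cdot\cO_{X\times\Gm}$. It is stable under $T\times\Gm$. We define
$$p\colon Z:=\Bl_{\fb}(B/G)\longrightarrow B/G.$$

\begin{prop}\label{cobordism}\hfill
\begin{enumerate}
\item The morphism $p$ is a $T\times\Gm$--equivariant minimal resolution. Its restriction to $\{t\neq0\}$ is $Y\times\Gm\to X\times\Gm$.
\item The fixed locus $Z^{\Gm}$ is an \'etale locally trivial fibration over $S/G$, with fibre $(Y_x^\perp)^{\Gm}$ over the image of $x\in S$.
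\item Every connected component $F$ of $Z^{\Gm}$ satisfies $\mu(F)\geq c-1$. Equality holds if $N$ is unimodular.
\end{enumerate}
\end{prop}

\begin{proof}
Equivariance and the description over $\{t\neq0\}$ are clear. This open subset contains the preimage of $X\setminus(S/G)$ and has no fixed points. Smoothness and relative nefness can be checked after an \'etale base change. So it suffices to work in a chart at a point $x\in S$, chosen as in Proposition \ref{localproduct}. Taking invariants in \eqref{chartB} gives
$$(B/G)\times_XX'\ \cong\ B_U/H\ \cong\ (A\times W/H\times\A^1)\times_{X''}X'.$$

The formation of $\fb$ commutes with flat base change. Hence we may compute it on $A\times W/H\times\A^1$, starting from $\fa_x$. By \eqref{linearB}, a homogeneous element $\varphi\in\fa_x$ pulls back to
$$\varphi(tw)=t^{\deg\varphi}\varphi(w).$$
So on $\{t\neq0\}$ we obtain the ideal generated by the functions $\varphi(w)$. Since $t$ is not a zero divisor modulo these functions, they generate $\fb$ everywhere. It follows that
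$$Z\times_XX'\ \cong\ (A\times Y_x^\perp\times\A^1)\times_{X''}X'.$$
This isomorphism is equivariant if $\Gm$ acts trivially on $X'$ and $A$, by dilations on $Y_x^\perp$, and with weight $-1$ on $\A^1$. Together with Proposition \ref{localproduct} this proves (1) and (2). At a fixed point $(a,y,0)$ the sum of the weights is $\mu(y)-1$. As $\dim W=c$, assertion (3) follows from Lemma \ref{weights}.
\end{proof}

We denote by
\begin{equation}\label{Yplus}
Y^+:=p^{-1}(N^+/G)
\end{equation}
the resulting minimal resolution of $N^+/G$.

\section{Wall crossing}\label{secwalls}

Both $Y\times\Gm$ and $Y^+$ are open subsets of $Z$. To compare their equivariant derived categories, we pass from one to the other by crossing one fixed component at a time. In Subsection \ref{onewall} we recall what happens at a single component. In Subsection \ref{ordering} we use projectivity to put the components in a suitable order.

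\subsection{A single fixed component}\label{onewall}

Let $T\times\Gm$ act on a smooth connected quasiprojective variety $\Omega$. For a connected component $F$ of $\Omega^{\Gm}$ we set
$$F^0:=\{z\mid\lim_{s\to0}s\cdot z\in F\},\qquad F^\infty:=\{z\mid\lim_{s\to\infty}s\cdot z\in F\}.$$
These subsets are smooth and locally closed \cite{BB}. Like $F$, they are $T$--stable because $T$ is connected. Let $-\eta$ be the sum of the negative weights of $\Gm$ on the tangent spaces of $\Omega$ along $F$. The \textit{window} $\cW\subset\Db_{T\times\Gm}(\Omega)$ is the full subcategory of complexes whose derived restriction to $F$ has all $\Gm$--weights in $[0,\eta)$.

The following result is \cite[Theorem 3.5.2]{BFK} in the case of a torus and zero potential; see also \cite[Theorem 1]{BFK} and \cite[Theorem 2.10]{HL}.

\begin{thm}[Ballard--Favero--Katzarkov, Halpern-Leistner]\label{window}
Assume that $F^0$ and $F^\infty$ are closed in $\Omega$ and that $\mu(F)\geq0$. Then the restriction $\cW\to\Db_{T\times\Gm}(\Omega\setminus F^0)$ is an equivalence, the restriction $\cW\to\Db_{T\times\Gm}(\Omega\setminus F^\infty)$ is fully faithful, and there is a semiorthogonal decomposition
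$$\Db_{T\times\Gm}(\Omega\setminus F^\infty)=\big\langle\underbrace{\Db_T(F),\ldots,\Db_T(F)}_{\mu(F)\text{ copies}},\ \cW\big\rangle.$$
\end{thm}

The case $F^0=\Omega$ is allowed; then $\cW=0$. We obtain a fully faithful dg functor from $\Db_{T\times\Gm}(\Omega\setminus F^0)$ to $\Db_{T\times\Gm}(\Omega\setminus F^\infty)$ by extending to $\cW$ and restricting.

\begin{remark}\label{linear}
This functor does not change the restriction of a complex to $\Omega\setminus(F^0\cup F^\infty)$. Moreover, let $\Omega\to X$ be a $T$--equivariant and $\Gm$--invariant morphism. Perfect complexes pulled back from $[X/T]$ have weight zero along $F$, so $\cW$ is stable under tensoring with them. Hence the functor is linear over $\Perf([X/T])$.
\end{remark}

\subsection{Ordering the fixed components}\label{ordering}

Let $X$ be a quasiprojective $T$--variety and let $Q=\Spec_X\cR$, where $\cR$ is a $T$--equivariant $\Z$--graded $\cO_X$--algebra of finite type. Let $Z$ be a smooth connected variety with an action of $T\times\Gm$ and an equivariant projective morphism $p\colon Z\to Q$. We denote by $Z^0$ and $Z^\infty$ the sets of points which have a limit for $s\to0$ and $s\to\infty$, respectively. Since $p$ is proper, they are the preimages of the corresponding subsets of $Q$. In particular they are closed.

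\begin{prop}\label{chain}
Assume that $\mu(F)\geq0$ for every connected component $F$ of $Z^{\Gm}$. Then there is a semiorthogonal decomposition
$$\Db_{T\times\Gm}(Z\setminus Z^\infty)=\big\langle\cA,\ \Db_{T\times\Gm}(Z\setminus Z^0)\big\rangle,$$
where $\cA$ has a semiorthogonal decomposition into $\mu(F)$ copies of $\Db_T(F)$ for each $F$. The embedding of the last component is linear over $\Perf([X/T])$ and does not change restrictions to $Z\setminus(Z^0\cup Z^\infty)$.
\end{prop}

\begin{proof}
Choose a $\Gm$--linearized line bundle $L$ on $Z$ which is very ample over $Q$. Over an affine open subset of $X$, finitely many eigensections of $L$ embed $Z$ equivariantly as a closed subvariety of $\PP^l\times Q$, where
$$s\cdot[z_0:\ldots:z_l]=[s^{m_0}z_0:\ldots:s^{m_l}z_l].$$
At a fixed point, all non-zero coordinates have the same exponent $m_i$. This exponent is determined by the action on the fibre of $L$. So it only depends on the fixed component $F$, and we denote it by $m(F)$. We have
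$$m(F)=\min\{m_i\mid z_i\neq0\}\ \text{ for }z\in F^0,\qquad m(F)=\max\{m_i\mid z_i\neq0\}\ \text{ for }z\in F^\infty.$$
This has two consequences.

(a) If $F_1\neq F_2$ and $z\in F_1^0\cap F_2^\infty$, then $m(F_1)<m(F_2)$. Indeed, $p(z)$ has both limits and $Q$ is affine over $X$, so $p(z)$ is fixed. Since $z$ is not fixed, it has non-zero coordinates with different exponents.

(b) The closure of $F^0$ is contained in the union of $F^0$ and of the $F_1^0$ with $m(F_1)>m(F)$. Indeed, the union of the $F_1^0$ with $m(F_1)\geq m(F)$ is closed, since it is defined in $Z^0$ by the vanishing of coordinates. On its open subset where $m(F_1)=m(F)$, the limit map is a morphism, so $F^0$ is closed there. In the same way, the closure of $F^\infty$ is contained in the union of $F^\infty$ and of the $F_1^\infty$ with $m(F_1)<m(F)$.

Now we number the fixed components $F_1,\ldots,F_r$ such that $m(F_1)\leq\ldots\leq m(F_r)$. By (b), the sets
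$$C_j:=\bigcup_{k>j}F_k^0\qquad\text{and}\qquad C'_j:=\bigcup_{k\leq j}F_k^\infty$$
are closed. Consider the open subsets
$$O_j:=Z\setminus(C_j\cup C'_j)\quad(0\leq j\leq r),\qquad\Omega_j:=Z\setminus(C_j\cup C'_{j-1})\quad(1\leq j\leq r).$$
Then $O_0=Z\setminus Z^0$ and $O_r=Z\setminus Z^\infty$. By (a), both $F_j^0$ and $F_j^\infty$ are contained in $\Omega_j$. They are closed in $\Omega_j$, since they equal $\Omega_j\cap C_{j-1}$ and $\Omega_j\cap C'_j$. Moreover,
$$\Omega_j\setminus F_j^0=O_{j-1}\qquad\text{and}\qquad\Omega_j\setminus F_j^\infty=O_j.$$
We conclude by applying Theorem \ref{window} and Remark \ref{linear} to $\Omega_1,\ldots,\Omega_r$.
\end{proof}

\section{The derived category of a minimal resolution}\label{secmain}

We now have all the tools to compare a minimal resolution with the wonderful blow-up. In Subsection \ref{decomposition} we prove the decomposition \eqref{ours}. In Subsection \ref{modulispace} we interpret the resolution as a moduli space. In Subsection \ref{linearcase} we apply the torus equivariant form of the decomposition to linear actions.

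\subsection{The semiorthogonal decomposition}\label{decomposition}

Let $M$ be a $(G,T)$--variety of dimension $n$ and let $f\colon Y\to X=M/G$ be a minimal resolution. Following the sequence \eqref{tower} and using \eqref{Yplus}, we define minimal resolutions $Y_c\to N_c/G$ by
$$Y_n:=Y,\qquad Y_{c-1}:=Y_c^+.$$
For $c\geq1$, let $Z_c$ be the variety which Proposition \ref{cobordism} associates to $Y_c$, and let $\Sigma_c\subset Z_c$ be the fixed locus of the new factor $\Gm$. It is a smooth $T_c$--variety, and it is an \'etale locally trivial fibration over $N_c^{(c)}/G$. Since $M^{(c)}\times\Gm^{n-c}$ is dense in $N_c^{(c)}$, its fibres are the fixed loci $(Y_x^\perp)^{\Gm}$ in the transversal slices of $Y$ itself at points $x\in M^{(c)}$.

\begin{thm}\label{main}
Let $M$ be a $(G,T)$--variety of dimension $n$ with wonderful blow-up $\tM$, and let $Y\to X=M/G$ be a minimal resolution. Then there are a fully faithful functor $\Phi\colon\Db_T(Y)\to\Db_{G\times T}(\tM)$ and a semiorthogonal decomposition
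$$\Db_{G\times T}(\tM)=\big\langle\cA_1,\ldots,\cA_n,\ \Phi(\Db_T(Y))\big\rangle$$
with the following properties.
\begin{enumerate}
\item The category $\cA_c$ has a semiorthogonal decomposition into $\mu(F)$ copies of $\Db_{T_c}(F)$ for each connected component $F$ of $\Sigma_c$.
\item We have $\mu(F)\geq c-1$. If $M$ is unimodular, so that $Y$ is an arbitrary projective crepant resolution, then $\mu(F)=c-1$.
\item The functor $\Phi$ is linear over $\Perf([X/T])$, and it is the natural identification over the free locus $M^{(0)}/G$.
\end{enumerate}
\end{thm}

\begin{proof}
Assertion (2) follows from Proposition \ref{cobordism}(3) and Lemma \ref{depth}.

Fix $c\geq1$ and let $B$ be the deformation space of $N_c$. By (2), Proposition \ref{chain} applies to $p\colon Z_c\to B/G$ over the $T_c$--variety $N_c/G$. The morphisms $p$ and $B\to B/G$ are proper. So $Z_c^0$ and $Z_c^\infty$ are the preimages of $B^0/G$ and $B^\infty/G$, that is,
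$$Z_c\setminus Z_c^0=Y_c\times\Gm\qquad\text{and}\qquad Z_c\setminus Z_c^\infty=Y_{c-1}.$$
Since $\Db_{T_c\times\Gm}(Y_c\times\Gm)=\Db_{T_c}(Y_c)$, we obtain
$$\Db_{T_{c-1}}(Y_{c-1})=\big\langle\cA_c,\ \Db_{T_c}(Y_c)\big\rangle$$
with $\cA_c$ as in (1). Combining these decompositions for $c=n,\ldots,1$ yields
$$\Db_{T_0}(Y_0)=\big\langle\cA_1,\ldots,\cA_n,\ \Db_T(Y)\big\rangle.$$

The group $G$ acts freely on $N_0$. Hence $N_0/G$ is smooth and equal to its minimal resolution $Y_0$. By Proposition \ref{torsor}, the left hand side is $\Db_{G\times T}(\tM)$.

All quotient stacks which occur map to $[X/T]$. The preimage of $M^{(0)}$ in $N_c$ does not meet $N_c^{(c)}$, so the sets $Z_c^0$ and $Z_c^\infty$ have no points over $M^{(0)}/G$. Thus (3) follows from the last sentence of Proposition \ref{chain}.
\end{proof}

If $T$ is trivial, then $T_c$ acts on $\Sigma_c$ with finite stabilizers, and $[\Sigma_c/T_c]$ is a smooth Deligne--Mumford stack over $S_c/G$ of dimension less than $n$. This is the stack mentioned in the introduction. We record the basic case.

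\begin{cor}
Let $G\subset Sl_n(\C)$ be any finite subgroup. The derived category of every projective crepant resolution of $\C^n/G$ is a semiorthogonal component of the $G$--equivariant derived category of the wonderful blow-up of $\C^n$.
\end{cor}

\begin{remark}
The simplest example already shows that $\Phi$ is not a pullback. Let $G\subset Sl_2(\C)$ be cyclic of order three, so that $\tM=\Bl_0\C^2$. The exceptional curve of $\tM/G$ has discrepancy $1$, while the two exceptional curves of $Y$ are crepant. Hence neither surface dominates the other. The dilations have three fixed points on $Y$, with weights $(3,-1)$, $(1,1)$ and $(-1,3)$. Thus $\cA_2$ is generated by three exceptional objects. So is $\cB_2=\Db_G(\mathrm{pt})$ in \eqref{orlov}.
\end{remark}

\subsection{Minimal resolutions as moduli spaces}\label{modulispace}

In this subsection $T$ is trivial.

\begin{definition}
An object $\cE\in\Db_G(\tM)$ with proper support is a \textit{simple complex} if $\Hom(\cE,\cE)=\C$ and $\Ext^i(\cE,\cE)=0$ for $i<0$. A smooth variety $Y$ is a \textit{fine moduli space of simple complexes} if there is a family $\cE\in\Db_G(Y\times\tM)$, with support proper over $Y$, such that
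\begin{enumerate}
\item the derived fibres $\cE_y$ are pairwise non-isomorphic simple complexes, and
\item all Kodaira--Spencer maps $T_yY\to\Ext^1(\cE_y,\cE_y)$ are bijective.
\end{enumerate}
\end{definition}

Since $Y$ is smooth, condition (2) says that the family is the universal deformation of each of its members.

\begin{thm}\label{moduli}
Every minimal resolution $f\colon Y\to M/G$ is a fine moduli space of simple complexes on $\tM$. The complex $\cE_y$ is supported over $f(y)$. If $f(y)$ is a free orbit, then $\cE_y$ is the structure sheaf of this orbit.
\end{thm}

\begin{proof}
The dg functor $\Phi$ is linear over $\Perf(X)$ and $Y$ is proper over $X$. By \cite[Theorem 1.1.3]{BNP}, every such functor from $\Perf(Y)$ to $\Db_G(\tM)$ is the integral transform of a bounded coherent complex on the derived fibre product $Y\times_X[\tM/G]$. Let $\cE$ be the direct image of this complex on $Y\times[\tM/G]$. Its support is proper over $Y$, and $\cE_y=\Phi(\cO_y)$ is supported over $f(y)$. By Theorem \ref{main}(3) it is the structure sheaf of the orbit if $f(y)$ is free.

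As $\Phi$ is fully faithful, we have
$$\Ext^i(\cE_y,\cE_{y'})=\Ext^i_Y(\cO_y,\cO_{y'})$$
for all $i$, $y$ and $y'$. This gives condition (1). A tangent vector at $y$ defines a self-extension of $\cO_y$, and the corresponding first order deformation of $\cE_y$ is the image of this extension under $\Phi$. So the Kodaira--Spencer map is the composite of the isomorphisms
$$T_yY\cong\Ext^1_Y(\cO_y,\cO_y)\overset{\Phi}{\longrightarrow}\Ext^1(\cE_y,\cE_y),$$
which gives condition (2).
\end{proof}

\begin{remark}
By Proposition \ref{torsor}, the $\cE_y$ are complexes of sheaves on $N_0$ which are equivariant under the infinite reductive group $\widehat G=G\times\Gm^n$. If $M$ is affine, then $N_0$ is quasi-affine. The general $\cE_y$ is the structure sheaf of a closed free $\widehat G$--orbit. In the terminology of \cite{BT} it is a $(\widehat G,h)$--constellation for the Hilbert function $h(\rho)=\dim\rho$. Thus all crepant resolutions of $M/G$ parametrize degenerations of the same constellations on the same $\widehat G$--variety, provided that we allow the limits to be complexes.
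\end{remark}

\subsection{Linear actions}\label{linearcase}

Let $G\subset Gl(V)$ be a finite subgroup, $n=\dim V$, and let $f\colon Y\to V/G$ be a minimal resolution. The dilations of $V$ lift to $Y$. Their fixed components are smooth projective subvarieties of $f^{-1}(0)$, and $Y$ is a union of affine bundles over them. Let $\tP$ be the iterated blow-up of $\PP(V)$ along the strict transforms of the $\PP(V^H)$, for all subgroups $H\neq1$, in order of increasing dimension.

\begin{thm}\label{exceptional}
The category $\Db_G(\tP)$ has a full exceptional collection. For every minimal resolution $Y$ of $V/G$ and every connected component $F$ of $Y^{\Gm}$, it contains $\Db(F)$ as a semiorthogonal component.
\end{thm}

\begin{proof}
We apply Proposition \ref{chain} to $Z=Y$ and $Q=V/G$, with base a point. Here $Z^0=Y$ and $Z^\infty=f^{-1}(0)$, and $\mu(F)\geq n$ by Lemma \ref{weights}. Hence $\Db(F)$ is a semiorthogonal component of $\Db_{\Gm}(Y\setminus f^{-1}(0))$. Next we apply Theorem \ref{main} to $M=V\setminus\{0\}$ and $T=\Gm$. The closure of $M^{(c)}$ is the union of the $V^H\setminus\{0\}$ of codimension $c$. So $\tM$ is a principal $\Gm$--bundle over $\tP$, and $\Db_{G\times\Gm}(\tM)=\Db_G(\tP)$. This proves the second assertion.

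For the first one, let more generally a finite group $K$ act linearly on a vector space $V$, not necessarily faithfully. Let $\cL$ be a finite $K$--stable set of proper subspaces which is closed under intersection, and let $\tP(V,\cL)$ be the corresponding iterated blow-up of $\PP(V)$. We show by induction on $\dim V$ that $\Db_K(\tP(V,\cL))$ has a full exceptional collection.

The category $\Db_K(\PP(V))$ has the full exceptional collection $\rho\otimes\cO(i)$, where $\rho$ is irreducible and $0\leq i<\dim V$. The centre of each blow-up is the disjoint union of the strict transforms of the $\PP(L)$, for the $L\in\cL$ of a fixed dimension. The strict transform of $\PP(L)$ is $\tP(L,\cL_L)$, where $\cL_L$ consists of the members of $\cL$ properly contained in $L$ \cite{DP,Li}. So the $K$--equivariant derived category of the centre is a direct sum of categories $\Db_{K_L}(\tP(L,\cL_L))$, where $K_L$ is the stabilizer of $L$. These have full exceptional collections by induction. We conclude with the equivariant blow-up formula \cite{Orl,BS}.
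\end{proof}

\section{Outlook}\label{secoutlook}

We have placed the orbifold $[M/G]$ and all projective crepant resolutions of $M/G$ in one category which depends only on the action. We end with the questions which separate this result from the two conjectures recalled in the introduction.

\subsection{Cancellation}

The decompositions \eqref{orlov} and \eqref{ours} have the same multiplicities, but in general their components differ. The first step of the proof of Theorem \ref{exceptional} shows the same pattern. For $G\subset Sl(V)$ it decomposes $\Db_{\Gm}(Y\setminus f^{-1}(0))$ into $n$ copies of each $\Db(F)$, while $\Db_G(\PP(V))$ consists of $n$ copies of $\Db_G(\mathrm{pt})$. A positive answer to the following question would imply Reid's conjecture for projective resolutions.

\begin{ques}
Can the subcategory $\Phi(\Db(Y))$ be carried to $\Db_G(M)$ by mutations inside $\Db_G(\tM)$, after refining the $\cA_c$ and $\cB_c$?
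\end{ques}

\subsection{Stability}

The complexes in Theorem \ref{moduli} are selected by conditions on weights, and these depend on $Y$. In \cite{CI} and \cite{BT} the objects are selected by a parameter $\theta$.

\begin{ques}
Are the $\cE_y$ the stable objects of their class for a Bridgeland stability condition on the complexes in $\Db_G(\tM)$ with proper support? If so, are the different crepant resolutions connected by varying this stability condition?
\end{ques}

\subsection{Other models}

Projectivity of $Y$ was used to write $Y$ as a blow-up and to order the fixed components. Smoothness was needed for Theorem \ref{window}.

\begin{ques}
Does Theorem \ref{main} hold for proper crepant resolutions which are not projective? What is its analogue for a singular minimal model of $M/G$?
\end{ques}

\end{document}
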